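\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\wind}{\mathop{\mathrm{wind}}}

\begin{document}

\title{The pure critical exponent problem for the $p$-Laplacian\\ in the plane: no solutions or infinitely many}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the smooth bounded planar domains in which the pure critical exponent problem for the $p$-Laplacian, $1<p<2$, is solvable. A simply connected domain other than the plane carries no nontrivial solution of finite energy, whatever its shape and regularity. In the whole plane the only ones are the Talenti functions and their opposites. A smooth bounded domain with a hole carries infinitely many solutions. No symmetry is assumed, and the hole may have any size. The nonexistence results rest on an index argument of Hopf type, which replaces Pohozaev's identity.

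\medskip
{\sc Keywords:} Critical Sobolev exponent, $p$-Laplacian, simply connected domains, quasiregular maps, Palais-Smale sequences, sign-changing solutions.

\medskip
{\sc Mathematics Subject Classification (2020): 35J92, 35B33, 35B53, 35J20}
\end{abstract}

\section{Introduction}

We study the problem
\begin{equation}\label{P}
-\Delta_pu=|u|^{p^*-2}u\quad\text{in }\Omega,\qquad u\in\mathcal D^{1,p}_0(\Omega),
\end{equation}
where $\Omega$ is a domain of $\R^N$, $1<p<N$ and $p^*:=Np/(N-p)$. The space $\mathcal D^{1,p}_0(\Omega)$ is the completion of $C_c^\infty(\Omega)$ for the norm $\|u\|:=\|\nabla u\|_{L^p}$, and equals $W^{1,p}_0(\Omega)$ when $\Omega$ is bounded. Solutions are the critical points of
$$
J(u):=\frac1p\int_\Omega|\nabla u|^pdx-\frac1{p^*}\int_\Omega|u|^{p^*}dx .
$$
We denote by $S$ the best Sobolev constant and put $\sigma:=S^{N/p}$, $c_\infty:=\sigma/N$.

For $p=2$, Pohozaev's identity \cite{Po} excludes nontrivial solutions in strictly starshaped domains. Coron \cite{Co} found a positive solution when $\Omega$ has a small hole, and Bahri and Coron \cite{BC} when $\Omega$ has nontrivial reduced $\Z_2$-homology. Topology does not decide the matter, since Dancer \cite{Da}, Ding \cite{Di2} and Passaseo \cite{Pa} constructed contractible domains with solutions. The problem of describing the domains in which \eqref{P} is solvable is recalled in \cite{MP}, together with that of multiplicity in domains with holes of arbitrary size.

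For $p\ne2$, positive solutions were excluded in starshaped domains by Guedda and V\'eron \cite{GV}, and in half-spaces by Mercuri and Willem \cite{MW}. In $\R^N$ they are the Talenti functions \cite{Ve,Sc}, even without finite energy \cite{CMR,Zh}. Mercuri and Pacella \cite{MP} obtained a finite number of solutions in symmetric domains, when the hole is small or the orbits are large. Mercuri, Sciunzi and Squassina \cite{MSS} obtained one solution without symmetry when the hole is small.

Sign-changing solutions are harder to exclude, because unique continuation is not known in general. Mercuri \cite{M1} recently proved it in the plane, and deduced that \eqref{P} has no nontrivial solution in a half-plane or in a starshaped planar domain of class $C^2$. Axially symmetric solutions in higher dimensions are treated in \cite{M2}. For supercritical exponents, Molle and Passaseo \cite{MoP} proved nonexistence in certain thin planar domains which are not starshaped. All these nonexistence results come from identities of Pohozaev type, and so restrict the shape of the domain.

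In this paper we show that for $N=2$ the shape plays no role. Set
$$
\mu:=\frac{2-p}p,\qquad p':=\frac p{p-1},\qquad b:=\frac12\mu^{1-p},
$$
and write the Talenti functions, or \emph{bubbles}, as
$$
U_{\lambda,y}(x):=\lambda^{-\mu}\Big(b+\frac1{p'}\Big|\frac{x-y}\lambda\Big|^{p'}\Big)^{-\mu},\qquad\lambda>0,\ y\in\R^2 .
$$

\begin{theorem}[Simply connected domains]\label{A}
Let $N=2$, $1<p<2$, and let $\Omega\ne\R^2$ be a simply connected domain, not necessarily bounded or smooth. Then $u=0$ is the only solution of \eqref{P}.
\end{theorem}

\begin{theorem}[The whole plane]\label{B}
Let $N=2$, $1<p<2$ and $\Omega=\R^2$. Then the nontrivial solutions of \eqref{P} are the functions $\pm U_{\lambda,y}$. In particular none of them changes sign.
\end{theorem}

Both statements fail in higher dimensions. We have already mentioned the contractible examples. Entire sign-changing solutions exist for $p=2$, $N\ge3$ \cite{Di1,DMPP}, and for every $1<p<N$ when $N\geq4$ \cite{CL}.

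Theorems \ref{A} and \ref{B} imply that all Palais-Smale sequences lose energy in integer multiples of $c_\infty$. This leads to the following converse of Theorem \ref{A}.

\begin{theorem}[Domains with a hole]\label{C}
Let $N=2$, $1<p<2$, and let $\Omega$ be a smooth bounded domain which is not simply connected. Then \eqref{P} has infinitely many solutions, and at least one of them is positive.
\end{theorem}

Hence \emph{a smooth bounded planar domain carries a nontrivial solution if and only if it is not simply connected, and in that case it carries infinitely many.} This answers the questions of \cite{MP} recalled above in dimension two.

Let us describe the proofs. At each point a positive solution is tangent to exactly one bubble. The second order deviation from that bubble is a trace-free matrix field $E$, familiar from the classification of entire solutions \cite{SZ,CFR,Ou}. In the plane, the singularities of $E$ have nonpositive index. The Dirichlet condition forces $E$ to have winding number $2$ near the boundary, which is impossible in a disc.

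This reasoning goes back to Hopf's theorem on constant mean curvature spheres \cite{Ho}. Comparison with a family of solutions realizing every first order jet is due to G\'alvez and Mira \cite{GM}, and was applied to overdetermined problems by Mira \cite{Mi}. Here no second boundary condition is available, and the boundary information comes from the degeneration of the tangent bubbles as $u\to0$. Critical points of $u$, where the equation is singular, are handled with quasiregular maps, a tool used for the planar $p$-Laplacian in \cite{Ma,M1}. A result of the same flavour as Theorem \ref{A} is Wente's uniqueness theorem for $H$-systems \cite{We}, which relies on a conformal invariance that \eqref{P} lacks.

The first step towards Theorem \ref{C} adapts the scheme of \cite{BC}. In the second step many negative bubbles are placed near the boundary, next to a positive solution. This configuration is reminiscent of the solutions in \cite{DMPP}, but we use no Lyapunov-Schmidt reduction.

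The paper is organized as follows. In Section \ref{S2} we derive global compactness from Theorems \ref{A} and \ref{B}. In Section \ref{S3} we estimate the energy of families of bubbles along a closed curve. Theorem \ref{C} is proved in Sections \ref{S4} and \ref{S5}. Section \ref{S6} contains the proof of Theorems \ref{A} and \ref{B}; it uses only \eqref{size} and \eqref{mono} below and may be read first. Section \ref{S7} gives an extension and some comments.

\section{Global compactness in the plane}\label{S2}

From now on $N=2$ and $1<p<2$. We put $q:=p^*-1>1$, $a:=(2-p)/(p-1)$ and $u_\pm:=\max(\pm u,0)$. The bubbles satisfy $\|U_{\lambda,y}\|^p=\int U_{\lambda,y}^{p^*}=\sigma$ and
\begin{equation}\label{size}
C^{-1}\le\lambda^{-a/p}(\lambda+|x-y|)^aU_{\lambda,y}(x)\le C .
\end{equation}
If $\|u_1\|,\|u_2\|\le M$ and $O$ is measurable, the usual pointwise inequality for $p<2$ and H\"older's inequality give
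\begin{equation}\label{mono}
\int_O\big(|\nabla u_1|^{p-2}\nabla u_1-|\nabla u_2|^{p-2}\nabla u_2\big)\cdot\nabla(u_1-u_2)\ge c_pM^{p-2}\|\nabla(u_1-u_2)\|^2_{L^p(O)} .
\end{equation}
In Sections \ref{S2}--\ref{S5} the domain $\Omega$ is smooth and bounded.

\begin{theorem}[Palais-Smale sequences of arbitrary sign]\label{GC}
Let $J(u_n)\to c$ and $J'(u_n)\to0$. Along a subsequence there are a solution $v$ of \eqref{P}, an integer $m\ge0$, signs $s_i=\pm1$, scales $\lambda_n^i\to0$ and points $y_n^i\to y^i\in\bar\Omega$, $1\le i\le m$, such that
$$
\Big\|u_n-v-\sum_{i=1}^ms_iU_{\lambda^i_n,y^i_n}\Big\|\to0,\qquad c=J(v)+mc_\infty,
$$
and, as measures on $\bar\Omega$,
$$
(u_n)_\pm^{p^*}dx\rightharpoonup v_\pm^{p^*}dx+\sigma\sum_{s_i=\pm1}\delta_{y^i}.
$$
\end{theorem}

\begin{proof}
The sequence is bounded, since $J(u)-J'(u)u/p^*=\|u\|^p/2$. By \cite[Theorem 2.2]{MP} with the trivial group (see also \cite{MW} and \cite[Theorem D]{M1}), $u_n$ equals, up to $o(1)$, a solution $v$ plus finitely many concentrating rescalings of nontrivial solutions in the plane or in a half-plane. Theorem \ref{A} excludes the half-plane, and Theorem \ref{B} identifies the other profiles.

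We may assume that the profiles are pairwise asymptotically orthogonal. Indeed, the sum of a maximal group of profiles with comparable scales and centres is a limit of rescalings of $u_n$. It therefore solves the equation in $\R^2$, and is zero or a single signed bubble. The last two assertions follow from this orthogonality.
\end{proof}

We also use the cone $\mathcal P:=\{u\in W^{1,p}_0(\Omega):u\ge0\}$ and the functional
$$
I(u):=\frac1p\int_\Omega|\nabla u|^pdx-\frac1{p^*}\int_\Omega u_+^{p^*}dx ,
$$
which agrees with $J$ on $\mathcal P$. Since $\|u_-\|^{p-1}\le\|I'(u)\|$, Theorem \ref{GC} applies to Palais-Smale sequences of $I$, with $v\ge0$ and all $s_i=1$. The functionals $I,J$ and their derivatives are uniformly continuous on bounded sets.

Homology is singular, with rational coefficients. Let $F$ be $I$ or $J$, and write $F^c:=\{F<c\}$. Suppose that the levels of all Palais-Smale sequences of $F$ lie in a set $\mathcal L$ whose points are more than $\eta$ apart, where $0<\eta<c_\infty$. For $c\in\mathcal L$ and $0<\alpha<\eta$ define
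$$
C(F,c):=H_*(F^{c+\eta},F^c),\qquad G_\alpha(F,c):=\{|F-c|<\alpha,\ \|F'\|<\alpha\},\qquad Y_\alpha:=F^c\cup G_\alpha(F,c).
$$
By excision, $H_*(Y_\alpha,F^c)=H_*(G_\alpha,G_\alpha\cap F^c)$.

\begin{lemma}\label{loc}
\begin{itemize}
\item[i)] If $c<c'$ belong to $\mathcal L$ and $H_*(F^{c'},F^{c+\eta})\ne0$, then $C(F,e)\ne0$ for some $e\in\mathcal L\cap(c,c')$.
\item[ii)] For every $\alpha$, each class in $C(F,c)$ is represented by a relative cycle of $(G_\alpha,G_\alpha\cap F^c)$. If $F=I$, this cycle can be taken in $\mathcal P$.
\item[iii)] For every $\alpha$ there is $\alpha'<\alpha$ such that a relative cycle of $(Y_{\alpha'},F^c)$ which is trivial in $C(F,c)$ is trivial in $H_*(Y_\alpha,F^c)$.
\end{itemize}
\end{lemma}

\begin{proof}
Chains have compact support, so the deformation lemma gives $H_*(F^{c_2},F^{c_1})=0$ whenever $[c_1,c_2)$ misses $\mathcal L$. This proves i), and shows that $C(F,c)=H_*(F^{c+\varepsilon},F^c)$ for $0<\varepsilon\le\eta$.

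The set $\{|F-c|\le1,\ \|F'\|\le1\}$ is bounded. Apply the quantitative deformation lemma \cite[Lemma 2.3]{Wi} to $\{\|F'\|\ge\alpha/2\}$. For each small $\delta$ we get $\varepsilon\in(0,\alpha)$ and a deformation which does not increase $F$, moves points by at most $\delta$, and takes $F^{c+\varepsilon}\cap\{\|F'\|\ge\alpha/2\}$ into $F^c$. If $\delta$ is small, it takes $F^{c+\varepsilon}$ into $Y_\alpha$. It also keeps $Y_{\alpha'}$ inside $Y_\alpha$ at all times, where $\alpha':=\min(\varepsilon,\alpha/2)$. This proves ii) and iii).

Finally, $I$ does not increase along the segment from $u$ to $u_+$, and this segment is short when $I'(u)$ is small. So for $F=I$ we may start from a smaller $\alpha$ and take positive parts.
\end{proof}

\section{Energy estimates for bubbles along a closed curve}\label{S3}

In Sections \ref{S3}--\ref{S5} we assume that $\Omega$ is not simply connected. Let $\gamma_0:S^1\to\Gamma_0$ be a positively oriented parametrization of its outer boundary, with inner normal $\nu$. There is a continuous map $\Theta:\bar\Omega\to S^1$ such that
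$$
\Theta\big(\gamma_0(z)+s\nu(z)\big)=z\qquad\text{for }z\in S^1\text{ and small }s\ge0 .
$$
Indeed, if $x_0$ lies in a hole, the map so prescribed on a collar of $\Gamma_0$ has the form $e^{i\varphi(x)}(x-x_0)/|x-x_0|$ with $\varphi$ real and continuous, and it suffices to extend $\varphi$.

Fix a small $r>0$ and let $\gamma:=\gamma_0+2r\nu$. Let $W_\lambda:=(U_{\lambda,0}-\tau_\lambda)_+$, where $\tau_\lambda$ is the value of $U_{\lambda,0}$ on $|x|=r$. The Sobolev inequality reads
$$
J(u)\ge\psi(\|u\|_{L^{p^*}}),\qquad\psi(s):=\frac Sps^p-\frac1{p^*}s^{p^*}.
$$
The function $\psi$ increases up to $s_0:=\sigma^{1/p^*}$, where it equals $c_\infty$, and then decreases. Fix $T>2$ with $\psi(Ts_0/2)\le-2c_\infty$, and let $\D:=\{z\in\C:|z|\le T\}$. For $z\in\D^k$ define
$$
w_z^\lambda(x):=\max_{1\le i\le k}|z_i|\,W_\lambda\big(x-\gamma(z_i/|z_i|)\big),
$$
where the terms with $z_i=0$ are zero, and $w^\lambda:=0$ if $k=0$. This function belongs to $\mathcal P$ and is supported within distance $3r$ of $\Gamma_0$. It depends continuously on $(z,\lambda)$ and is symmetric in the $z_i$.

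\begin{lemma}\label{fam}
\begin{itemize}
\item[i)] For fixed $k$ and $\lambda\to0$, we have $J(w^\lambda_z)\le kc_\infty+o(1)$ on $\D^k$ and $J(w_z^\lambda)\le(k-3)c_\infty+o(1)$ on $\partial\D^k$.
\item[ii)] Let $k$ be fixed, $\lambda_n\to0$, $z_n\to z$ and $w_n:=w^{\lambda_n}_{z_n}$. If $\liminf J(w_n)\ge kc_\infty$, then all $|z_i|=1$, $J'(w_n)\to0$ and $w_n^{p^*}dx\rightharpoonup\sigma\sum_i\delta_{\gamma(z_i)}$.
\item[iii)] There is $\kappa>0$ such that, for all large $k$ and all $0<\lambda\le1/k$,
$$
J(w_z^\lambda)\le kc_\infty-\kappa k(k\lambda)^a\ \text{ on }\D^k,\qquad J(w^\lambda_z)\le(k-2)c_\infty\ \text{ on }\partial\D^k .
$$
\end{itemize}
\end{lemma}

\begin{proof}
Constants may depend on $r$, but not on $k,\lambda,z$. We have $\|W_\lambda\|^p\le\sigma$ and $\int W_\lambda^{p^*}\ge\sigma-p^*\tau_\lambda\int U_{\lambda,0}^q\ge\sigma-C\lambda^a$. Hence
$$
J(tW_\lambda)\le\psi(\|tW_\lambda\|_{L^{p^*}})+C\lambda^a\qquad\text{for }0\le t\le T.
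$$
Order the indices so that $|z_1|\ge\dots\ge|z_k|$, and call $f_i$ the $i$-th function in the maximum. Put $m_1:=0$ and $m_i:=\min(f_i,\max_{j<i}f_j)$. Repeated use of $J(\max(f,g))+J(\min(f,g))=J(f)+J(g)$ gives
\begin{equation}\label{lat}
J(w^\lambda_z)=\sum_i\big(J(f_i)-J(m_i)\big).
\end{equation}
The same identity holds for $J'$, and for $p^*$-th powers. Let $s_i:=\|f_i\|_{L^{p^*}}$ and $s_i':=\|m_i\|_{L^{p^*}}\le s_i$. Then
\begin{equation}\label{def}
J(w_z^\lambda)\le kc_\infty-\sum_id_i+Ck\lambda^a,\qquad d_i:=c_\infty-\psi(s_i)+\psi(s_i').
\end{equation}
If $s_i'\ge s_0$ then $d_i\ge c_\infty$. If $s_i'\le s_0$ then $\psi(s_i')\ge\frac S2(s_i')^p$. In both cases
\begin{equation}\label{di}
d_i\ge C^{-1}\min\{1,(s_i-s_0)^2+(s_i')^p\}.
\end{equation}
On $\partial\D^k$ we have $|z_1|=T$, so $d_1\ge3c_\infty$ for small $\lambda$. This proves i).

In the situation of ii), we must have $d_i\to0$ and $J(m_i)-\psi(s_i')\to0$. Thus $|z_i|=1$ and $\|m_i\|\to0$, and the conclusion follows from the analogues of \eqref{lat}.

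To prove iii), divide $S^1$ into $\lfloor k/2\rfloor$ equal arcs, and assign an arbitrary argument to each vanishing $z_i$. For at least $k/2$ indices $i$ there is $j<i$ whose argument lies in the same arc. Consider such an $i$. If $|z_i|<1/2$, then $d_i\ge C^{-1}$. Otherwise $|z_j|\ge|z_i|\ge1/2$, and the centres of $f_i$ and $f_j$ are at distance at most $C/k$. By \eqref{size}, for large $k$ we have $m_i\ge C^{-1}\lambda^{a/p}k^a$ on a disc of radius $1/k$. Therefore
$$
(s_i')^p\ge C^{-1}\lambda^ak^{ap-(2-p)}=C^{-1}(k\lambda)^a .
$$
By \eqref{di}, $\sum d_i\ge C^{-1}k(k\lambda)^a$. For large $k$ the last term in \eqref{def} is thus at most $\frac13\sum d_i$, and both inequalities follow.
\end{proof}

\section{Existence of a positive solution}\label{S4}

Suppose that \eqref{P} has at most finitely many positive solutions. By Theorem \ref{GC}, the Palais-Smale levels of $I$ lie in a finite union $\mathcal L\supset c_\infty\Z$ of cosets of $c_\infty\Z$, so Lemma \ref{loc} applies to $I$.

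\begin{prop}\label{pos}
Under this assumption there is $e\in\mathcal L\setminus c_\infty\Z$ with $C(I,e)\ne0$.
\end{prop}

If there were no positive solution we could take $\mathcal L=c_\infty\Z$. The proposition therefore proves the assertion on positive solutions in Theorem \ref{C}.

\begin{proof}
By Lemma \ref{fam} i), for small $\lambda$ the map $w^\lambda$ takes the orientation class of $(\D^k,\partial\D^k)$ to a class $y_k\in C(I,kc_\infty)$, independent of $\lambda$. The class $y_0$ of the point $0$ is nonzero, because $I\ge0$ where $\|u_+\|_{L^{p^*}}\le s_0$ and $I\ge c_\infty$ where equality holds. For large $k$ we have $y_k=0$, by Lemma \ref{fam} iii). Choose $k\ge1$ with $y_{k-1}\ne0$ and $y_k=0$, and put $c:=kc_\infty$.

Let $P_k$ be the polynomial expressing the product of $k$ complex numbers through their first $k$ power sums. Fix $\tau>0$ smaller than the $L^1$ norm of every positive solution. Define
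$$
\Pi(u):=P_k\Big(\frac1\sigma\int\Theta\,u_+^{p^*},\dots,\frac1\sigma\int\Theta^ku_+^{p^*}\Big)\quad\text{if }\|u\|_{L^1}<\tau,
$$
and $\Pi(u):=1$ otherwise. By Theorem \ref{GC}, a Palais-Smale sequence at level $c$ with $\|u_n\|_{L^1}\le\tau$ consists, along a subsequence, of exactly $k$ bubbles. Then $\|u_n\|_{L^1}\to0$ and $\Pi(u_n)\to\prod_i\Theta(y^i)\in S^1$. So, for small $\alpha$, the function $\Pi$ is continuous and nowhere zero on $G_\alpha=G_\alpha(I,c)$. Let $\vartheta\in H^1(G_\alpha)$ be the pull-back under $\Pi$ of the generator of $H^1(\C\setminus\{0\})$.

Take $\alpha'$ as in Lemma \ref{loc} iii), and then $\lambda$ small. By Lemma \ref{fam}, the compact set $A:=\{z:I(w_z^\lambda)\ge c\}$ has a neighbourhood $V$ in the interior of $\D^k$ on which
$$
w^\lambda_z\in G_{\alpha'},\qquad \textstyle\prod_i z_i\ne0,\qquad\big|\Pi(w_z^\lambda)-\prod_iz_i/|z_i|\big|<1 .
$$
Since $y_k=0$, Lemma \ref{loc} iii) shows that the orientation class of $(V,V\setminus A)$ has zero image in $H_*(G_\alpha,G_\alpha\cap I^c)$. The same is then true of its cap product with $(w^\lambda)^*\vartheta$.

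On $V$, the class $(w^\lambda)^*\vartheta$ is the sum of the $k$ angular classes of the variables $z_i$. The $i$-th of them is dual to the hypersurface $\{z_i>0\}$. Permutations of the $z_i$ preserve both $w^\lambda$ and the orientation. So the image of the cap product is $\pm k$ times the class of the chain $w^\lambda(\D^{k-1}\times[0,T])$. Hence this chain is trivial in $H_*(Y_\alpha,I^c)$.

Its boundary consists of the face $z_k=0$, which represents $\pm y_{k-1}$, and of faces which are mapped into $I^{c-c_\infty}$ by Lemma \ref{fam} i). It follows that $y_{k-1}$ has zero image in $H_*(I^c,I^{c-c_\infty})$. As $y_{k-1}\ne0$, we obtain $H_*(I^c,I^{c-c_\infty+\eta})\ne0$, and Lemma \ref{loc} i) concludes the proof.
\end{proof}

\section{Existence of infinitely many solutions}\label{S5}

\begin{proof}[Proof of Theorem \ref{C}]
Assume by contradiction that \eqref{P} has finitely many solutions. Then Lemma \ref{loc} applies to $I$ and $J$, with $\mathcal L:=\{J(v):v\text{ solves \eqref{P}}\}+c_\infty\Z$. By Proposition \ref{pos} there are $e\in\mathcal L\setminus c_\infty\Z$ and $0\ne\xi\in C(I,e)$. We adjoin $k$ negative bubbles to $\xi$, and show that the resulting class is both zero and nonzero.

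\medskip
\noindent 1) \emph{The product class.} If $\zeta_n\to\zeta$ in $\mathcal P$, $\lambda_n\to0$ and $w_n:=w^{\lambda_n}_{z_n}$ with $k$ fixed, then $\|\min(\zeta_n,w_n)\|\to0$. Indeed, $w_n\to0$ in measure, so $\int_{\zeta_n<w_n}|\nabla\zeta_n|^p\to0$. Also, $\zeta_n$ tends to zero in measure after rescaling around any of the bubbles, so $\int_{w_n\le\zeta_n}|\nabla w_n|^p\to0$.

Put $H^\lambda(\zeta,z):=\zeta-w^\lambda_z$. We deduce that, as $\lambda\to0$, uniformly for $z\in\D^k$ and for $\zeta$ in compact subsets of $\mathcal P$,
\begin{equation}\label{split}
\begin{gathered}
H^\lambda_+=\zeta+o(1),\qquad H^\lambda_-=w_z^\lambda+o(1),\\
J(H^\lambda)=I(\zeta)+J(w_z^\lambda)+o(1),\qquad J'(H^\lambda)=I'(\zeta)-J'(w^\lambda_z)+o(1).
\end{gathered}
\end{equation}
Let $c:=e+kc_\infty$, and represent $\xi$ by a relative cycle $\mathsf x$ in $\mathcal P$. By \eqref{split} and Lemma \ref{fam} i), for small $\lambda$ the chain $H^\lambda(\mathsf x\times\D^k)$ defines a class $\xi_k\in C(J,c)$. Applying the same argument to a homology between two representatives, we see that $\xi_k$ depends neither on $\mathsf x$ nor on the small parameter $\lambda$.

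\medskip
\noindent 2) \emph{For suitable $r$ and $k$, $\xi_k=0$.} Chains are compact and our sublevel sets are open. After multiplying by a cut-off function, we may therefore assume that all functions in $\mathsf x$ vanish within distance $3r$ of $\Gamma_0$, for some $r>0$. We use this $r$ in Section \ref{S3}. Then $J(H^\lambda)=I(\zeta)+J(w^\lambda_z)$ exactly.

Fix $k$ so large that Lemma \ref{fam} iii) holds and $\kappa k>\eta$. For all $\lambda\in(0,1/k]$ the chain $H^\lambda(\mathsf x\times\D^k)$ is a relative cycle of $(J^{c+\eta},J^c)$. For $\lambda=1/k$ it lies in $J^c$. Thus $\xi_k=0$. From now on $r$ and $k$ are fixed.

\medskip
\noindent 3) \emph{One bubble in each sector.} Let $\omega_j:=\exp(2\pi ij/k)$. Partition $\bar\Omega$ into sectors $S_1,\dots,S_k$ by writing $\Theta(x)=\omega_j\exp(it(x))$ for $x\in S_j$, with $-\pi/k<t(x)\le\pi/k$. The open sets $Q_s:=\{x\in\Omega:|t(x)|>s\pi/k\}$, $0<s<1$, separate the sectors. Put $Q:=Q_{1/2}$. Let $d$ be the bounded Lipschitz distance between finite measures on $S^1$, and define
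$$
\beta_j(u):=\int_{S_j}(1+it(x))\,u_-^{p^*}dx,\qquad\mathfrak d(u):=\|u_-\|_{L^1}+d\Big(\Theta_\#(u_-^{p^*}dx),\ \sigma\sum_j\delta_{\omega_j}\Big).
$$
We write $\beta:=(\beta_1,\dots,\beta_k)$ and $\bar\sigma:=(\sigma,\dots,\sigma)\in\C^k$.

Since there are finitely many solutions, Theorem \ref{GC} provides $\tau>0$ with the following property.

\begin{itemize}
\item[$(*)$] A Palais-Smale sequence for $J$ at level $c$ with $\mathfrak d(u_n)\le\tau$ has, along a subsequence, a weak limit $v\ge0$ and exactly $k$ negative bubbles. They concentrate at points $x_j\in S_j$ with $|t(x_j)|<\pi/(4k)$.
\end{itemize}
Moreover $J(v)\in e+c_\infty\Z$, so that $v\neq 0$, and $v>0$ by the strong maximum principle \cite{Va}. Set $\mathcal O_\alpha:=\{u\in G_\alpha(J,c):\mathfrak d(u)<\tau\}$.

\medskip
\noindent 4) \emph{Separating the negative bubbles.} Let $M$ bound the norms of the elements of $G_\eta(J,c)\cup G_\eta(I,e)$. For $\|u\|\le M$ and $\varphi\in W^{1,p}_0(Q)$ put
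$$
K_u(\varphi):=\int_Q\frac1p|\nabla(u+\varphi)|^p-\frac1{p^*}(u+\varphi)_-^{p^*}-u_+^q\varphi\;dx .
$$
By \eqref{mono} and the H\"older and Sobolev inequalities, there is $\delta>0$ such that $K_u$ is strongly convex on the ball $\|\varphi\|\le\delta$, uniformly for $\|u_-\|_{L^{p^*}(Q)}\le\delta$. Its derivative at $0$ is the restriction of $J'(u)$. So, if in addition $J'(u)$ is small, $K_u$ has a unique minimizer $\varphi_u$ in the ball, and it is interior.

Set $Ru:=u+\varphi_u$. Then $\varphi_u$ depends continuously on $u|_Q\in W^{1,p}(Q)\cap L^{p^*}(Q)$, and
\begin{equation}\label{R}
\|Ru-u\|\le C\|J'(u)\|,\qquad-\Delta_pRu=u_+^q-(Ru)_-^q\ \text{ in }Q .
\end{equation}
The convexity of $s\mapsto s_+^{p^*}$ gives $J(u+\varphi)-J(u)\le K_u(\varphi)-K_u(0)$. Hence
\begin{equation}\label{R2}
J(u+s\varphi_u)\le J(u)\qquad\text{for }0\le s\le1 .
\end{equation}
If $u\ge0$ then $Ru\ge0$, as one sees by testing \eqref{R} with $(Ru)_-$, whose norm is small. By $(*)$, $R$ is defined on $\mathcal O_\alpha$ for small $\alpha$. We claim that, for small $\alpha$,
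\begin{equation}\label{sep}
Ru\ge0\ \text{ in }Q_{3/4}\qquad\text{for all }u\in\mathcal O_\alpha .
\end{equation}

It suffices to consider a sequence as in $(*)$. The function $g_n:=(Ru_n)_-$, extended by zero outside $\Omega$, satisfies $-\Delta_pg_n\le g_n^q$ near $\overline{Q_{2/3}}$, and $g_n\to0$ in $L^{p^*}(Q)$. By Moser iteration and Caccioppoli's inequality, $g_n\to0$ in $L^\infty(Q_{2/3})$ and in $W^{1,p}(Q_{2/3})$. Let $\hat u_n$ solve
$$
-\Delta_p\hat u_n=\min\{(u_n)_+^q,1\}-g_n^q\ \text{ in }Q_{2/3},\qquad\hat u_n+g_n\in W^{1,p}_0(Q_{2/3}).
$$
By comparison, $Ru_n\ge\hat u_n$. The $\hat u_n$ are uniformly bounded, and they converge in $W^{1,p}$ to the solution $\hat u\in W^{1,p}_0(Q_{2/3})$ of $-\Delta_p\hat u=\min\{v^q,1\}$. By \cite{Li} the convergence holds in $C^1(\overline{Q_{3/4}})$. As $v>0$, the strong maximum principle and the Hopf lemma \cite{Va} for $\hat u$ give $\hat u_n>0$ in $Q_{3/4}$ for large $n$. This proves \eqref{sep}.

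\medskip
\noindent 5) \emph{A homomorphism which detects $\xi_k$.} By \eqref{sep}, the restriction of $(Ru)_-$ to each sector belongs to $W^{1,p}_0(\Omega)$. If $\beta(Ru)=\bar\sigma$, each of these $k$ functions has $L^{p^*}$ norm $s_0$, and so has energy at least $c_\infty$. With \eqref{R2} this gives
\begin{equation}\label{ridge}
u\in\mathcal O_\alpha,\quad\beta(Ru)=\bar\sigma\qquad\Longrightarrow\qquad J(u)\ge I((Ru)_+)+kc_\infty .
\end{equation}
For a sequence as in $(*)$, $Ru_n$ is also a Palais-Smale sequence, by \eqref{R}. Thus $I((Ru_n)_+)\to e$ and $\beta_j(Ru_n)\to\sigma(1+it(x_j))$. In particular,
\begin{equation}\label{dd}
\beta(Ru_n)=\bar\sigma\ \text{ for all }n\qquad\Longrightarrow\qquad\mathfrak d(u_n)\to0 .
\end{equation}
We can therefore fix $\alpha$ so small that \eqref{sep} holds and, on $\mathcal O_\alpha$, we have $I((Ru)_+)<e+\eta$, while $\beta(Ru)=\bar\sigma$ implies $\mathfrak d(u)<\tau/2$. Together with \eqref{ridge}, this shows that
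$$
\Sigma:=\{u\in\mathcal O_\alpha:\ \beta(Ru)=\bar\sigma,\ I((Ru)_+)\ge e\}
$$
is closed in $Y_\alpha$ and disjoint from $J^c$. Let $\Psi(u):=((Ru)_+,\beta(Ru))$. By excision and the K\"unneth formula we obtain a homomorphism
$$
\Lambda:\ H_*(Y_\alpha,J^c)\to H_*(\mathcal O_\alpha,\mathcal O_\alpha\setminus\Sigma)\xrightarrow{\ \Psi_*\ }H_*\big((I^{e+\eta},I^e)\times(\C^k,\C^k\setminus\{\bar\sigma\})\big)\simeq C(I,e).
$$

\medskip
\noindent 6) \emph{Conclusion.} Let $\alpha'$ be given by Lemma \ref{loc} iii) for $J$ at level $c$. For each permutation $\pi$, let $B_\pi$ be the closed polydisc of radius $\rho$ centred at $(\omega_{\pi(1)},\dots,\omega_{\pi(k)})$. By Lemma \ref{loc} ii) we may represent $\xi$ by a cycle $\mathsf x$ with support $|\mathsf x|\subset\mathcal P\cap G_{\alpha''}(I,e)$, for any $\alpha''$. Choosing first $\rho$, then $\alpha''$ and $\mathsf x$, and then $\lambda$ small, we have:
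\begin{itemize}
\item[a)] $H^\lambda(|\mathsf x|\times B_\pi)\subset\mathcal O_\alpha$;
\item[b)] $H^\lambda(|\mathsf x|\times\D^k)\subset Y_{\alpha'}$;
\item[c)] $H^\lambda(\zeta,z)\in\Sigma$ only if $z$ is an interior point of some $B_\pi$.
\end{itemize}
Property a) follows from \eqref{split}, since for $z\in B_\pi$ the bubbles have distinct centres close to the $\gamma(\omega_j)$, and weights close to $1$. For b) and c), let $\alpha''_n\to0$, and let $\lambda_n\to0$ so fast that the errors in \eqref{split} tend to zero. If $J(H^{\lambda_n}(\zeta_n,z_n))\ge c$, then Lemma \ref{fam} ii) applies, and $H^{\lambda_n}(\zeta_n,z_n)$ is a Palais-Smale sequence at level $c$. This gives b). If the sequence lies in $\Sigma$, then by \eqref{dd} every limit of $z_n$ is the centre of some $B_\pi$. This gives c).

By b), Step 2 and Lemma \ref{loc} iii), the cycle $H^\lambda(\mathsf x\times\D^k)$ is trivial in $H_*(Y_\alpha,J^c)$. By a) and c), its image under $\Lambda$ is the sum over $\pi$ of the classes of $\Psi\circ H^\lambda(\mathsf x\times B_\pi)$.

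Now let $\lambda\to0$ with $\mathsf x$ fixed. For $z\in B_\pi$ we have $w^\lambda_z\to0$ in $W^{1,p}(Q)$, so that $RH^\lambda=R\zeta-w^\lambda_z+o(1)$. By Step 1, uniformly on $|\mathsf x|\times B_\pi$,
$$
\Psi(H^\lambda(\zeta,z))\to(R\zeta,b_\pi(z)),\qquad b_\pi(z)_{\pi(j)}:=\sigma|z_j|^{p^*}\big(1+i\arg(z_j/\omega_{\pi(j)})\big).
$$
The map $b_\pi$ is an orientation preserving diffeomorphism which takes the centre of $B_\pi$ to $\bar\sigma$. By \eqref{R2}, the map $\zeta\mapsto R\zeta$ is homotopic to the inclusion, as a map into the pair $(I^{e+\eta},I^e)$. So for small $\lambda$ each of the $k!$ terms equals $\xi$. We obtain $k!\,\xi=0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{A} and Theorem \ref{B}}\label{S6}

We begin with the behaviour of solutions at the boundary and at infinity.

\begin{lemma}\label{dec}
Let $\Omega\subset\R^2$ be simply connected, and let $u$ be a solution of \eqref{P}, extended by zero. Then $u$ is continuous in $\R^2$ and $|u(x)|\le C(1+|x|)^{-a}$. If $\Omega\ne\R^2$ and $u\ge0$, then $u(x)=o(|x|^{-a})$ as $|x|\to\infty$.
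\end{lemma}

\begin{proof}
Test the equation with $\varphi\min\{1,u_\pm/\delta\}$, where $0\le\varphi\in C^\infty_c(\R^2)$, and let $\delta\to0$. This gives $-\Delta_p|u|\le|u|^q$ in $\R^2$. Let $\bar u\in\mathcal D^{1,p}_0(\R^2)$ solve $-\Delta_p\bar u=|u|^q$. Then $|u|\le\bar u$, so $-\Delta_p\bar u=f(x,\bar u)$ with $f(x,s):=\min\{|u(x)|,|s|\}^q$. By \cite[Theorem 1.1]{Ve}, finite energy entire solutions of an equation with $|f(x,s)|\le|s|^q$ are bounded by $C(1+|x|)^{-a}$. In particular $u$ is bounded, and hence of class $C^{1,\alpha}_{\rm loc}$ in $\Omega$.

Since $\Omega$ is simply connected, every circle centred at a point of $\R^2\setminus\Omega$ meets $\R^2\setminus\Omega$. As $p>1$, the complement therefore satisfies a $p$-capacity density condition, with a constant depending only on $p$. By the boundary estimate of \cite{GZ}, bounded solutions with bounded right-hand side and zero boundary values are locally H\"older continuous across $\partial\Omega$, uniformly in $\Omega$.

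Now let $u\ge0$ and, after a translation, $0\notin\Omega$. Suppose that $L:=\limsup_{|x|\to\infty}|x|^au(x)>0$, and take a sequence $x_n$ realizing $L$. With $R_n:=|x_n|$, the functions $u_n(x):=R_n^au(R_nx)$ satisfy $-\Delta_pu_n=R_n^{-p'}u_n^q$ in $\Omega/R_n$. A subsequence converges locally uniformly in $\R^2\setminus\{0\}$ to a function $u_\infty\le L|x|^{-a}$. The limit is $p$-harmonic where it is positive, and equality holds at some point.

The function $L|x|^{-a}$ is $p$-harmonic and has no critical points. So the strong comparison principle gives $u_\infty\equiv L|x|^{-a}$. This is impossible, because each $u_n$ vanishes somewhere on the unit circle.
\end{proof}

The main point is the following.

\begin{prop}\label{key}
Problem \eqref{P} has no positive solution in a simply connected domain $D\ne\R^2$.
\end{prop}

\begin{proof}
Suppose that $u$ is such a solution. By Lemma \ref{dec}, the sets $\{u\ge t\}$, $t>0$, are compact in $D$. Outside the critical set $Z:=\{x\in D:\nabla u(x)=0\}$ the function $u$ is real analytic. We give the proof in five steps.

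\medskip
\noindent 1) \emph{The tangent bubble.} Define on $D$
$$
v:=u^{-1/\mu},\qquad X:=|\nabla v|^{p-2}\nabla v,\qquad h:=\frac1v\Big(\frac{|X|^{p'}}{p'}+b\Big),\qquad y:=x-\frac Xh .
$$
A direct computation turns the equation for $u$ into
\begin{equation}\label{div}
\mathop{\rm div}X=2h .
\end{equation}
For the bubble $U_{\lambda,y_0}$ one finds $h\equiv1/\lambda$ and $y\equiv y_0$. Thus $U_{1/h(x),y(x)}$ is the unique bubble having the same value and gradient as $u$ at $x$.

By \cite[Theorem 2.1]{CM}, the field $|\nabla u|^{p-2}\nabla u$ belongs to $W^{1,2}_{\rm loc}(D)$. So $X$ and $\Phi:=(y,h):D\to\R^2\times\R$ are continuous and of class $W^{1,2}_{\rm loc}$. Since $DX=0$ a.e.\ on $Z=\{X=0\}$, equation \eqref{div} shows that $Z$ has measure zero. Put
$$
E:=DX-h\,{\rm Id}.
$$
This matrix is trace-free by \eqref{div}. Differentiating the definitions of $h$ and $y$, and using $|X|^{p'-2}X=\nabla v$, we obtain
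\begin{equation}\label{gradh}
v\nabla h=E^T\nabla v,\qquad Dy=-\frac Eh+\frac{X\otimes\nabla h}{h^2}.
\end{equation}
Define linear maps $L_x:\R^2\to\R^2\times\R$ and $A_x:\R^2\times\R\to\R^2$ by
$$
L_x\xi:=\Big(-\frac\xi h+\frac{\nabla v\cdot\xi}{vh^2}X,\ \frac{\nabla v\cdot\xi}v\Big),\qquad A_x(\xi,s):=\frac shX-h\xi ,
$$
with all coefficients evaluated at $x$. They depend continuously on $x\in D$, including at points of $Z$, and
\begin{equation}\label{AL}
D\Phi(x)=L_xE(x),\qquad A_xL_x={\rm Id}.
\end{equation}

Outside $Z$, use an orthonormal frame whose first vector is parallel to $\nabla v$. In this frame $DX=|\nabla v|^{p-2}\,{\rm diag}(p-1,1)\,D^2v$. Since $D^2v$ is symmetric and $E$ is trace-free,
$$
E=\begin{pmatrix}e_{1}&(p-1)e_{2}\\ e_{2}&-e_{1}\end{pmatrix}
$$
for some real numbers $e_1,e_2$. Hence
\begin{equation}\label{det}
-\det E\ge\frac{p-1}2|E|^2\qquad\text{in }D\setminus Z .
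\end{equation}

\medskip
\noindent 2) \emph{The function $u$ does not coincide with a bubble on any nonempty open set.} Suppose that the interior $O$ of $\{u=U_{\lambda,y_0}\}$ is nonempty. At a point of $\partial O\cap D$ other than $y_0$ we would have $\nabla u=\nabla U_{\lambda,y_0}\ne0$. By analyticity that point would belong to $O$. So $\partial O\cap D\subset\{y_0\}$. Since $D\setminus\{y_0\}$ is connected, $u=U_{\lambda,y_0}$ in $D$. This contradicts $u=0$ on $\partial D\ne\emptyset$.

In particular, $\Phi$ is not constant on any nonempty open set.

\medskip
\noindent 3) \emph{For every $T>0$ the set $\{h\le T\}$ is compact in $D$.} We first record a comparison estimate. Let $\{u_1,u_2\}$ consist of $u$ and a bubble, and let $O$ be a component of $\{u_1>u_2\}$ which is relatively compact in $D$. Test both equations with $\varphi:=(u_1-u_2)\chi_O$. By \eqref{mono} and the H\"older and Sobolev inequalities,
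$$
\|\varphi\|^2\le C\int_Ou_1^{p^*-2}\varphi^2\le C\|u_1\|_{L^{p^*}(O)}^{p^*-2}\|\varphi\|^2 .
$$
So there is $\kappa>0$, independent of the bubble and of $O$, with
\begin{equation}\label{comp}
\|u_1\|_{L^{p^*}(O)}\ge\kappa .
\end{equation}

Suppose that the assertion fails. As $h$ is continuous and $D\setminus Z$ is dense, there are $x_n\in D\setminus Z$ with $u(x_n)\to0$ and $h(x_n)\le T+1$. Let $U_n=U_{\lambda_n,y_n}$ be the tangent bubble at $x_n$, so that $\lambda_n\ge1/(T+1)$. Put $\ell_n:=\lambda_n+|y_n|$.

We have $\ell_n\to\infty$. Otherwise, along a subsequence, \eqref{size} would give $u(x_n)=U_n(x_n)\ge C^{-1}(1+|x_n|)^{-a}$. This would force $|x_n|\to\infty$ and contradict Lemma \ref{dec}. By \eqref{size} it follows that $U_n\to0$ locally uniformly in $\R^2$.

Choose $t_0>0$ with $\|u\|_{L^{p^*}(\{u<t_0\})}<\kappa$, and a compact connected set $K\subset D$ containing $\{u\ge t_0\}$. The open set $P_n:=\{u>U_n\}$ is relatively compact in $D$, by Lemma \ref{dec}, and it contains $K$ for large $n$. By \eqref{comp}, each of its components meets $K$. Hence $P_n$ is connected.

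Near $x_n$ the difference $u-U_n$ is analytic and solves a linear elliptic equation. It vanishes at $x_n$ together with its gradient, and by Step 2 it does not vanish identically. After a linear change of variables, its leading term is a homogeneous harmonic polynomial of degree at least two. So there are four short segments issuing from $x_n$ on which $u-U_n$ has the signs $+,-,+,-$ in cyclic order.

Join the two positive segments within $P_n$. We obtain a Jordan curve $\Gamma_n\subset P_n\cup\{x_n\}$ which separates the two negative segments near $x_n$. Since $D$ is simply connected, the interior of $\Gamma_n$ lies in $D$. It contains a component $O_n$ of $\{U_n>u\}$, and $\|U_n\|_{L^{p^*}(O_n)}\ge\kappa$ by \eqref{comp}. By scaling, for some constant $C$,
$$
|O_n\cap B(y_n,C\lambda_n)|\ge\lambda_n^2/C .
$$
Therefore $O_n$ contains a point of modulus at least $\ell_n/C'$, and so $\Gamma_n$ contains a point $z_n$ with $|z_n|\ge\ell_n/C'$. Then $\lambda_n+|z_n-y_n|\le(C'+1)|z_n|$, and \eqref{size} gives
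$$
u(z_n)\ge U_n(z_n)\ge|z_n|^{-a}/C''.
$$
Since $|z_n|\to\infty$, this contradicts Lemma \ref{dec}.

\medskip
\noindent 4) \emph{An argument principle.} We identify $\R^2$ with $\C$, put ${\bf e}:=(1,0)$, and denote by $\wind(f,\Gamma)$ the winding number of a nowhere vanishing field $f$ along a positively oriented Jordan curve $\Gamma$. We claim that, for every smooth Jordan curve $\Gamma\subset D\setminus Z$ on which $E\ne0$,
\begin{equation}\label{arg}
\wind(E{\bf e},\Gamma)\le0 .
\end{equation}
The field $E$ need not be continuous on $Z$, so we replace it by the finite difference
$$
E_\delta(x):=f_x(x+\delta{\bf e})-f_x(x),\qquad\text{where }f_x:=A_x\circ\Phi .
$$
This is continuous in $x$. By \eqref{AL}, $E_\delta/\delta\to E{\bf e}$ uniformly on $\Gamma$ as $\delta\to0$.

Given $x_0\in D$, choose a disc $B$ around it such that $A_xL_{x'}-{\rm Id}$ has operator norm at most $1/5$ for $x,x'\in B$. We have $Df_x(x')=A_xL_{x'}E(x')$. Put $f:=f_{x_0}$. By \eqref{det}, $|Df|^2\le-C\det Df$ a.e.\ in $B$. Moreover $f$ is not constant, since otherwise $E=0$ and $\Phi$ would be constant in $B$.

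Thus $\bar f$ is a nonconstant quasiregular map. By Sto\"\i low's factorization \cite[Chapter 5]{AIM}, $\bar f=g\circ\phi$, with $\phi$ an orientation preserving quasiconformal homeomorphism and $g$ holomorphic and nonconstant. In particular, $f$ is locally injective outside a discrete subset of $B$.

For $x\in B$ we also have $|D(f_x-f)\xi|\le\frac12|Df\,\xi|$ a.e.\ in $B$, for all $\xi\in\R^2$. Let $O\subset B$ be an open set which $f$ maps injectively onto a disc. Quasiconformal changes of variables preserve $W^{1,2}_{\rm loc}$, so $(f_x-f)\circ f^{-1}$ is Lipschitz on that disc with constant $1/2$. That is,
\begin{equation}\label{half}
\big|\big(f_x(x')-f_x(x'')\big)-\big(f(x')-f(x'')\big)\big|\le\frac12|f(x')-f(x'')|\qquad\text{for }x\in B,\ x',x''\in O .
\end{equation}

Let $\mathcal B$ be the set of points $x\in D$ at which $f_x$ is not locally injective. By \eqref{half}, $f$ is not locally injective at any point of $\mathcal B\cap B$. So $\mathcal B$ is locally finite. It misses $\Gamma$, where $E$ is continuous and invertible. By \eqref{half} and a covering argument, on any compact subset of $D\setminus\mathcal B$ we have $E_\delta\ne0$ for all small $\delta$. Since the interior of $\Gamma$ lies in $D$, the number $\wind(E{\bf e},\Gamma)$ is the sum of the winding numbers of $E_\delta$ along small circles around the finitely many points of $\mathcal B$ inside $\Gamma$.

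Let $x_0$ be such a point. Let $\Gamma'\subset B$ be a small circle around it, on which $g'\circ\phi\ne0$. By \eqref{half}, for small $\delta$ the field $E_\delta$ has the same winding number along $\Gamma'$ as $f(x+\delta{\bf e})-f(x)$. The complex conjugate of the latter is
$$
\big(\phi(x+\delta{\bf e})-\phi(x)\big)\cdot\frac{g(\phi(x+\delta{\bf e}))-g(\phi(x))}{\phi(x+\delta{\bf e})-\phi(x)} .
$$
The first factor does not vanish on the closed disc bounded by $\Gamma'$, so its winding number is zero. The second converges uniformly on $\Gamma'$ to $g'\circ\phi$, whose winding number is nonnegative. Hence $\wind(E_\delta,\Gamma')\le0$, and \eqref{arg} follows.

\medskip
\noindent 5) \emph{The winding number near the boundary.} On $Z$ we have $h=b/v\le b(\max u)^{1/\mu}$. So $Z$ is compact in $D$, by Step 3. Take a compact connected set $K_1\subset D$ containing $Z$, and $0<t<\min_{K_1}u$. Then $t$ is a regular value of $u$. Let $\Gamma_1$ be the outer boundary curve of the component of $\{u>t\}$ containing $K_1$. It encloses $Z$, and $\nabla v$ is an outer normal to it. Hence $\wind(\nabla v,\Gamma_1)=1$.

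Let $K_2\subset D$ be the union of $\Gamma_1$ and its interior. The function $h$ is smooth outside $Z$, so by Sard's theorem it has a regular value $T>\max_{K_2}h$. By Step 3, the component of $\{h<T\}$ containing $K_2$ is a smooth domain, relatively compact in $D$. Let $\Gamma$ be its outer boundary curve. Then $\nabla h$ is an outer normal to $\Gamma$. The region between $\Gamma_1$ and $\Gamma$ lies in $D\setminus Z$. Therefore
$$
\wind(\nabla h,\Gamma)=1,\qquad\wind(\nabla v,\Gamma)=1 .
$$
By \eqref{gradh}, $E\ne0$ on $\Gamma$, and so $\det E<0$ there by \eqref{det}. In complex notation, $E\xi=\varkappa_1\xi+\varkappa_2\bar\xi$ and $E^T\xi=\bar\varkappa_1\xi+\varkappa_2\bar\xi$, with $|\varkappa_2|>|\varkappa_1|$. The first identity in \eqref{gradh} then yields
$$
\wind(\nabla h,\Gamma)=\wind(\varkappa_2,\Gamma)-\wind(\nabla v,\Gamma).
$$
Thus $\wind(E{\bf e},\Gamma)=\wind(\varkappa_2,\Gamma)=2$, which contradicts \eqref{arg}.
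\end{proof}

\begin{proof}[Proof of Theorem \ref{A} and Theorem \ref{B}]
Let $\Omega$ be simply connected, possibly equal to $\R^2$, and let $u\ne0$ be a solution. Let $D$ be a nodal domain of $u$, that is, a component of $\{u\ne0\}$. By Lemma \ref{dec}, the functions $(|u|-t)_+\chi_D$, $t>0$, have compact support in $D$. Letting $t\to0$, we see that $|u|\chi_D\in\mathcal D^{1,p}_0(D)$, so this function is a positive solution of \eqref{P} in $D$. The Sobolev inequality gives $\int_D|\nabla u|^p\ge\sigma$. Hence there are finitely many nodal domains.

Suppose that $D$ is not simply connected and, say, $u>0$ in $D$. Then $D$ contains a Jordan curve whose interior is not contained in $D$. This interior lies in $\Omega$, so by the strong maximum principle $u$ is negative somewhere in it. Thus the curve encloses another nodal domain. Repeating the argument with that domain produces nested, and therefore distinct, nodal domains. After finitely many steps we reach a simply connected one.

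By Proposition \ref{key}, this nodal domain is $\R^2$. This proves Theorem \ref{A}. If $\Omega=\R^2$, it shows that $u$ has constant sign. The positive finite energy entire solutions are the functions $U_{\lambda,y}$ \cite{Ve,CMR}, and Theorem \ref{B} follows.
\end{proof}

\section{An extension}\label{S7}

Proposition \ref{key} also restricts the solutions in domains with holes.

\begin{theorem}
Let $\Omega\subset\R^2$ be a smooth bounded domain and let $u$ solve \eqref{P}. Then every nodal domain of $u$ contains a Jordan curve which encloses a hole of $\Omega$. In particular, if $\Omega$ is doubly connected, every nodal domain separates the two components of $\partial\Omega$.
\end{theorem}

\begin{proof}
The solution is continuous on $\bar\Omega$ and, as above, has finitely many nodal domains. Suppose that one of them contains no such curve. Then the interior of each Jordan curve in it lies in $\Omega$. The nesting argument of the previous proof produces a bounded simply connected nodal domain, which contradicts Proposition \ref{key}.
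\end{proof}

Our results are confined to $N=2$ and to the critical exponent. The exponent enters through the first identity in \eqref{gradh}, which expresses that the bubbles realize every first order jet with positive value exactly once. The dimension enters through \eqref{det} and the winding numbers. For $N\ge3$ and $p\neq2$ we do not address the existence of sign-changing solutions in half-spaces or in starshaped domains.

\end{document}
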